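\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\title{On weighted coverings of small sets\\ and the Levi-Hadwiger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every convex body $K\subset\R^n$ can be covered by $Cn2^n$
translates of $(1-\frac1{2n})K$, where $C$ is a universal constant. The best
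previous bound in the Levi-Hadwiger problem was $(1+o(1))2^n n\ln n$. It is due
to Rogers for centrally symmetric bodies and to Gorodzha in general. The main
step refines the bound $2^n$ for weighted coverings: points whose Macbeath
regions are large can be covered with a much smaller total weight.
The conjectured bound $2^n$ remains open.
\end{abstract}

\section{Introduction}

\subsection{Background and Motivation}

For a convex body $K\subset\R^n$, let $H(K)$ be the least number of smaller
positive homothets of $K$ that cover it. Equivalently, $H(K)$ is the least number
of directions that illuminate its boundary. The following problem goes back to
Levi \cite{Levi} and Hadwiger \cite{Had}.

\begin{conj}
Every convex body $K\subset\R^n$ satisfies $H(K)\le 2^n$, and parallelotopes are
the only extremal bodies.
\end{conj}

Levi settled the planar case. For the three-dimensional case see the recent
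preprint \cite{AHZ}. In high dimensions, the covering theorem of Rogers
\cite{Rog} gives
\begin{equation}\label{eq:rogers}
H(K)\le 2^n(n\ln n+n\ln\ln n+5n)
\end{equation}
for centrally symmetric $K$ and $n\ge3$, and the same bound with $\binom{2n}{n}$
in place of $2^n$ for all $K$; see \cite{RZ}. The latter bound was improved in
\cite{HSTV}, and then to $(4-c)^n$ by combining \cite{CHMT} with the slicing
theorem \cite{KL}.

Weighted coverings have led to further progress. Nasz\'odi \cite{N09} proved that
the fractional version of $H(K)$ is at most $2^n$ in the centrally symmetric case.
Artstein-Avidan and Slomka \cite{AS} determined when equality holds there, and
recovered \eqref{eq:rogers} by rounding a weighted covering to an ordinary one.
Gorodzha \cite{Gor} recently proved the fractional bound $2^n$ for all convex
bodies and deduced that
\begin{equation}\label{eq:gor}
H(K)\le 2^n\bigl(n\ln n+n\ln\ln n+O(n)\bigr).
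\end{equation}

The factor $n\ln n$ in \eqref{eq:rogers} and \eqref{eq:gor} is the cost of
rounding. For coverings of the whole space this cost is real: the preprint
\cite{OAI} constructs centrally symmetric bodies whose translative covering
density is of order $n\ln n$. In this paper we show that the logarithm can
nevertheless be removed when a body is covered by its own homothets.

\subsection{Definitions}

We write $N(A,T)$ for the least number of translates of $T$ that cover $A$,
$B_2^n$ for the Euclidean unit ball, and $h_K$, $\|\cdot\|_K$, $K^\circ$ for the
support function, the gauge and the polar of $K$. The letters $C,c$ denote
positive universal constants whose values may change from line to line.
Throughout, $\eps=1/n$.

For a convex body $G$, let $Z_G$ be a uniform random point of $G$, independent of
all other random objects present. We call $K$ \emph{centered} if $\E Z_K=0$, and
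\emph{isotropic} if moreover $Z_K$ has identity covariance matrix.

Let $K$ be centered. The \emph{Macbeath region} of $x\in K$, moved to the origin,
and its normalized size are
\[
M_x=(K-x)\cap(x-K),\qquad m(x)=n\Bigl(\frac{\vol M_x}{\vol K}\Bigr)^{1/n}.
\]
Thus $M_x$ consists of the vectors $b$ with $x\pm b\in K$. The normalization is
such that $m=1$ at the vertices of $(1-\eps)K$ when $K$ is a cube. For a random
point $X$ of $K$, put
\[
\alpha(X)=\sup_{u\in\R^n}\PP\bigl(X\in u+(1-2\eps)K\bigr).
\]

\subsection{Main Results}

\begin{thm}\label{thm:main}
For every $n\ge1$ and every convex body $K\subset\R^n$,
\[
H(K)\le N\Bigl(K,\bigl(1-\tfrac1{2n}\bigr)K\Bigr)\le Cn2^n .
\]
\end{thm}

This improves both \eqref{eq:rogers} and \eqref{eq:gor} by a factor of order
$\ln n$. It is derived from the following inequality for weighted coverings.

\begin{thm}\label{thm:gain}
Let $n\ge10$, let $K\subset\R^n$ be a centered convex body, and let $X$ be a
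random point of $\inte K$ with $m(X)\ge\ell$ almost surely. Then
\[
\alpha(X)\ge c\,\max\{1,\ell\}^{1/30}\,2^{-n}.
\]
\end{thm}

By the duality theorem \cite[Theorem 1.3]{AS}, this says that for $\ell\ge1$ the
set $\{m\ge\ell\}$ has a weighted covering by translates of $(1-2\eps)K$ of total
weight at most $C\ell^{-1/30}2^n$. The bound $\alpha(X)\ge c2^{-n}$ is contained
in \cite{Gor}. What is new is the dependence on $\ell$, with no loss depending on
the dimension. The exponent $1/30$ has not been optimized.

\subsection{Additional inequalities}

Only a small set of points can have small Macbeath regions. Theorem
\ref{thm:gain} therefore has a version that involves volume alone.

\begin{cor}\label{cor:vol}
Let $n\ge10$, let $K\subset\R^n$ be a centered convex body, and let
$U\subseteq(1-\eps)K$ be measurable with $\vol U=(\ell/n)^n\vol K>0$. Then some
translate of $(1-2\eps)K$ contains at least the proportion
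$c\max\{1,\ell\}^{1/60}2^{-n}$ of the volume of $U$.
\end{cor}

Theorem \ref{thm:main} follows from this by the greedy method of Lov\'asz
\cite{Lov}, whose geometric use is developed in \cite{N16}. One has to halve the
parameter $\ell$ of the uncovered set about $\log_2n$ times. The fractional bound
$2^n$ charges $Cn2^n$ translates for each halving. With Corollary \ref{cor:vol}
these costs form a geometric series.

\begin{rem}
We do not prove the conjecture, nor the weaker bound $H(K)\le C2^n$. The remaining
factor $n$ cannot be removed by strengthening Corollary \ref{cor:vol}, which is
sharp for $\ell$ of constant order. Indeed, let $K=[-1,1]^n$ and
$U=\{x:1-\frac32\eps\le|x_i|\le1-\eps\text{ for all }i\}$. Then $\ell=\frac12$, and
a translate of $(1-2\eps)K$ meets at most one of the $2^n$ components of $U$.
\end{rem}

Section \ref{sec:weighted} contains a volume bound for the set where $m$ is
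small, a weighted form of Gorodzha's overlap inequality, and a short proof of
Theorem \ref{thm:gain} for centrally symmetric bodies. The general case is
prepared in Section \ref{sec:prelim}. The three results above are proved in
Section \ref{sec:complete}.

\section{Weighted covering and Macbeath regions}\label{sec:weighted}

From now on $K\subset\R^n$ is a centered convex body. Unless stated otherwise
$n\ge10$, so that $(1-4\eps)^n\ge c$.

\subsection{Known inequalities}

We use the following results. For the classical ones see \cite{BGVV,Sch}.
\begin{enumerate}
\item[(F1)] $\vol(K\cap-K)\ge2^{-n}\vol K$ (Milman-Pajor \cite{MP}), and
$\vol K\cdot\vol K^\circ\le(C/n)^n$ (Blaschke-Santal\'o).
\item[(F2)] Every convex body $L$ satisfies $\vol(L-L)\le4^n\vol L$
(Rogers-Shephard). If $L=-L$, then $\vol L\cdot\vol L^\circ\ge c^n/n!$
(Bourgain-Milman \cite{BM}).
\item[(F3)] A probability density on $\R^n$ that is bounded by $a$ and has
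covariance matrix $\Sigma$ satisfies $\det\Sigma\ge(2\pi e)^{-n}a^{-2}$. This
holds because Gaussians maximize entropy for a given covariance.
\item[(F4)] A centered log-concave random variable of variance $1$ has density at
most $1$ and fourth moment at most $C$.
\item[(F5)] If $K$ is isotropic, then $B_2^n\subseteq K\subseteq(n+1)B_2^n$
(Kannan-Lov\'asz-Simonovits \cite{KLS}), and $(\vol K)^{1/n}\ge c$ (the slicing
theorem of Klartag and Lehec \cite{KL}).
\item[(F6)] Let $K$ be isotropic, let $(B_t)$ be a standard Brownian motion
independent of $Z_K$, and let $\bar z_t$ and $A_t$ be the conditional mean and
covariance of $Z_K$ given $tZ_K+B_t$. Then for all $t>0$,
\[
\frac{d}{dt}\E|\bar z_t|^2=\E\tr A_t^2\le Cn .
\]
The identity is a standard property of Eldan's stochastic localization. The
inequality is Guan's bound \cite{Guan}; see also \cite[Lemma 2.3]{KL}.
\end{enumerate}

\subsection{Volume bounds}

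Arya, da Fonseca and Mount \cite{AFM} counted small Macbeath regions by polarity
and the Bourgain-Milman inequality. The next lemma is a volumetric form of that
idea. Its proof changes variables by the gradient of a logarithmic Laplace
transform, as in Klartag \cite{Kla}.

\begin{lem}\label{lem:wet}
For every $\ell>0$, the set $A=\{x\in(1-\eps)K: m(x)\le\ell\}$ satisfies
$\vol A\le(C\ell^2/n)^n\vol K$.
\end{lem}

\begin{proof}
For $x\in\inte K$ put
\[
\Phi(x)=\ln\int_{\R^n}e^{\ip{x}{\theta}-h_K(\theta)}\,d\theta
=\ln\bigl(n!\,\vol (K-x)^\circ\bigr).
\]
Let $\Theta$ be a random vector with density $e^{-h_{K-x}(\theta)-\Phi(x)}$. Then
$\nabla\Phi(x)=\E\Theta$, and $\nabla^2\Phi(x)$ is the covariance matrix of
$\Theta$. Hence $\Phi$ is strictly convex and $\nabla\Phi$ is injective.

Let $x\in A$. The body $M_x^\circ$ is the convex hull of $\pm(K-x)^\circ$, so it
lies in $(K-x)^\circ-(K-x)^\circ$. By (F2), $e^{\Phi(x)}\ge c^n/\vol M_x$. The
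density of $\Theta$ is at most $e^{-\Phi(x)}$, so (F3) gives
\[
\det\nabla^2\Phi(x)\ge(cn/\ell)^{2n}(\vol K)^{-2}.
\]
Integration in polar coordinates gives $\E h_{K-x}(\Theta)=n$. Since
$h_{K-x}\ge\eps h_K$, Jensen's inequality yields $h_K(\nabla\Phi(x))\le n^2$.
Thus $\nabla\Phi(A)\subseteq n^2K^\circ$, and by (F1),
\[
(cn/\ell)^{2n}(\vol K)^{-2}\vol A\le\vol(n^2K^\circ)\le(Cn)^n/\vol K.\qedhere
\]
\end{proof}

\subsection{An overlap inequality}

Macbeath regions enter the covering problem through the following observation.
If $b\in M_x$, $z\in(1-4\eps)K$ and $y=x+b-z$, then
\begin{equation}\label{eq:feasible}
x-\tfrac12y=\tfrac12(x-b)+\tfrac12z\in(1-2\eps)K .
\end{equation}

Let $X$ be a random point of $\inte K$ and write $\alpha=\alpha(X)$. Given $X$,
choose $b$ uniformly in $M_X$, and put $\tilde X=X+b$. Note that $\tilde X\in K$.
The next lemma extends the reflection argument of Gorodzha
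\cite[Proposition 1]{Gor} so as to take $b$ into account.

\begin{lem}\label{lem:overlap}
Let $G\subseteq(1-4\eps)K$ be a convex body, and let $\rho_x$ be the density of
$b+Z_G$ given $X=x$.
\begin{enumerate}
\item[(i)] The density $f$ of $\tilde X+Z_G$ satisfies $\int f^2\le\alpha/\vol G$.
In particular, for every Borel set $\Omega$,
\begin{equation}\label{eq:mass}
\PP(\tilde X+Z_G\in\Omega)^2\le\alpha\,\frac{\vol\Omega}{\vol G}.
\end{equation}
\item[(ii)] If $p(x)=\PP(\tilde X+Z_G\in\Omega\mid X=x)$, then
$\E\bigl[p(X)^2/\|\rho_X\|_2^2\bigr]\le\alpha\vol\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\omega\ge0$ be a bounded Borel function, and let $\sigma$ be the measure
$\sigma(A)=\E[\omega(X)\one_A(\tilde X)]$. Put $f_\pm=\sigma*\one_{\pm G}/\vol G$.
The Fourier transforms of $\one_G$ and $\one_{-G}$ have the same modulus, so
$\|f_+\|_2=\|f_-\|_2$. Since $M_x=-M_x$,
\[
f_+(y)=\E\,\omega(X)\rho_X(y-X),\qquad f_-(y)=\E\,\omega(X)\rho_X(X-y).
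\]
By \eqref{eq:feasible}, $\rho_x(x-y)=0$ unless $x\in\frac12y+(1-2\eps)K$. The
Cauchy-Schwarz inequality therefore gives
$f_-(y)^2\le\alpha\,\E[\omega(X)^2\rho_X(X-y)^2]$. Integrating in $y$,
\begin{equation}\label{eq:L2}
\|f_+\|_2^2\le\alpha\,\E\bigl[\omega(X)^2\|\rho_X\|_2^2\bigr].
\end{equation}
For (i), take $\omega=1$ and use $\|\rho_x\|_2^2\le\|\rho_x\|_\infty\le1/\vol G$.
For (ii), take $\omega(x)=p(x)/\|\rho_x\|_2^2$. This function is bounded, because
$\rho_x$ is supported in $2K-x$. If $Q$ denotes the expectation in (ii), then
$Q=\int_\Omega f_+$, and the right side of \eqref{eq:L2} equals $\alpha Q$. Hence
$Q^2\le\alpha Q\vol\Omega$.
\end{proof}

Taking $G=(1-4\eps)K$ and $\Omega=2K$ in \eqref{eq:mass}, we recover the bound
\begin{equation}\label{eq:base}
\alpha\ge(1-4\eps)^n2^{-n}\ge c2^{-n}.
\end{equation}

\subsection{The centrally symmetric case}

When $K=-K$, a stronger form of Theorem \ref{thm:gain} has a short proof, which
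uses neither (F5) nor (F6). It is a quantitative version of an inclusion used for
the equality case in \cite[Section 3.2]{AS}.

\begin{prop}\label{prop:sym}
If $K=-K$, then $\alpha(X)\ge c\,(1+\E m(X))\,2^{-n}$.
\end{prop}

\begin{proof}
Every point $y$ of $x+M_x+(1-4\eps)K$ lies in $2K$ and, by symmetry, satisfies
\eqref{eq:feasible}. Integrating over $y\in2K$ and using the Brunn-Minkowski
inequality, we get
\[
\alpha\vol(2K)\ge\E\vol\bigl(M_X+(1-4\eps)K\bigr)
\ge\E\bigl(1-4\eps+\eps m(X)\bigr)^n\vol K .
\]
The last expectation is at least $(1-4\eps)^n(1+\E m(X))$.
\end{proof}

\section{The Levi-Hadwiger problem}

\subsection{Preliminary results}\label{sec:prelim}

\subsubsection{Random translations}

Let $G$ be a convex body with $\frac12B_2^n\subseteq G$, and let $S_G$ be its
surface area measure on the unit sphere. Put $\tau_G=S_G/(n\vol G)$. Since
$\int h_G\,d\tau_G=1$, the total mass of $\tau_G$ is at most $2$. Define the norm
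\[
\pi_G(v)=\frac n2\int|\ip{u}{v}|\,d\tau_G(u)
=\frac{|v|\,\vol_{n-1}(G|v^\perp)}{\vol G},
\]
where $G|v^\perp$ is the orthogonal projection of $G$ on $v^\perp$, and the
equality is Cauchy's formula.

\begin{lem}\label{lem:transl}
Let $G$ be a convex body containing $\frac12B_2^n$.
\begin{enumerate}
\item[(i)] For every $v\in\R^n$,\ \
$1-\pi_G(v)\le\PP(Z_G+v\in G)\le e^{-\pi_G(v)}$.
\item[(ii)] Let $b$ be uniform in a convex body, with covariance matrix $\Sigma$,
and let $\rho$ be the density of $b+Z_G$. Then
\[
\frac1{\|\rho\|_2^2}\ge c\vol G\cdot\Bigl(n\int|\Sigma^{1/2}u|\,d\tau_G(u)\Bigr)^{1/2}.
\]
\item[(iii)] Suppose that $\E e^{\ip{\xi}{V}}\le e^{\kappa^2|\xi|^2/2}$ for all
$\xi\in\R^n$, and that $\delta\ge16n\kappa^2$. Then
$\PP(Z_G+V\notin(1+\delta)G)\le e^{-n\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For $y\in G|v^\perp$, let $l(y)$ be the length of the chord of $G$ over $y$.
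For $t\ge0$,
\[
g(t):=\PP(Z_G+tv\in G)=\frac1{\vol G}\int_{G|v^\perp}(l(y)-t|v|)_+\,dy .
\]
This gives the lower bound, and shows that $g(0)=1$ and $g'(0^+)=-\pi_G(v)$. The
upper bound follows because $g$ is log-concave, by the Brunn-Minkowski inequality.

(ii) Let $b'$ be an independent copy of $b$. By (i) and the inequality
$e^{-t}\le t^{-1/2}$,
\[
\vol G\cdot\|\rho\|_2^2=\PP(Z_G+b-b'\in G)\le\E\,\pi_G(b-b')^{-1/2}.
\]
Put $I=\int|\Sigma^{1/2}u|\,d\tau_G$ and $\xi_u=\ip{u}{b-b'}/|\Sigma^{1/2}u|$. By
(F4), $\xi_u$ has density at most $1$, so $\E|\xi_u|^{-1/2}\le5$. Now
$\pi_G(b-b')=\frac{nI}2\int|\xi_u|\,d\tau'(u)$, where
$d\tau'=I^{-1}|\Sigma^{1/2}u|\,d\tau_G$ is a probability measure. Jensen's
inequality gives $\E\,\pi_G(b-b')^{-1/2}\le5(nI/2)^{-1/2}$.

(iii) Let $\|y\|_G=1+t$ with $t>0$. Choose $\theta\in G^\circ\subseteq2B_2^n$ with
$\ip{\theta}{y}=1+t$. If $y-V\in G$, then $\ip{\theta}{V}\ge t$, and this has
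probability at most $e^{-t^2/(8\kappa^2)}$. The density of $Z_G+V$ at $y$ is
$\PP(y-V\in G)/\vol G$. Therefore
\[
\PP\bigl(Z_G+V\notin(1+\delta)G\bigr)
\le\int_\delta^\infty n(1+t)^{n-1}e^{-t^2/(8\kappa^2)}\,dt
\le\int_\delta^\infty ne^{-nt}\,dt=e^{-n\delta}.\qedhere
\]
\end{proof}

\subsubsection{A splitting lemma}

\begin{lem}\label{lem:split}
Let $K$ be isotropic and $t>0$. On a suitable probability space, $Z_K=Z'+Z''$,
where
\[
\E e^{\ip{\xi}{Z'}}\le e^{|\xi|^2/(2t)}\quad(\xi\in\R^n),
\qquad \E|Z''|^2\le Cnt .
\]
\end{lem}

\begin{proof}
In the notation of (F6), let $Z''=\bar z_t$ and $Z'=Z_K-\bar z_t$. The second bound
follows by integrating (F6), since $\bar z_0=0$. Given $tZ_K+B_t=y$, the density
of $Z_K$ is proportional to $e^{\ip{y}{z}-t|z|^2/2}\one_K(z)$. By the
Brascamp-Lieb variance inequality, this density and all its exponential tilts have
covariance at most $t^{-1}\mathrm{Id}$. So the conditional logarithmic Laplace
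transform of $Z'$ has Hessian at most $t^{-1}\mathrm{Id}$. It vanishes to first
order at the origin, and the first bound follows.
\end{proof}

\subsubsection{Long axes of Macbeath regions}

Let $\Sigma_x$ be the covariance matrix of the uniform measure on $M_x$. The next
proposition is the main step of the paper.

\begin{prop}\label{prop:key}
There is a universal constant $R_0\ge1$ with the following property. Let $K$ be
isotropic, let $X$ be a random point of $\inte K$, and let
$R\ge\max\{R_0,2^n\alpha(X)\}$. Let $P_x$ be the orthogonal projection on the span
of the eigenvectors of $\Sigma_x^{1/2}$ whose eigenvalues are at least $R^{30}/n$.
Then
\[
\E\tr P_X\le n/R .
\]
\end{prop}

Here is the plan. If the conclusion fails, Lemma \ref{lem:overlap}(ii) forces the
normals of $K$ to be nearly orthogonal to a large subspace $F$. Then $Z_K$ absorbs
a small dilation of $\tilde X$ along $F$. We use this to place $\tilde X+Z_G$ in a
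copy of $2G$ that is contracted along $F$, which contradicts \eqref{eq:mass}. The
body $G$ is cut out of $K$ by the successive powers of the dilation, with
tolerances that grow like $(3/2)^j$. Averaging with a point of $K$ halves each
tolerance, and this pays for one more power of the dilation.

The argument exploits near equality in the packing argument of Danzer and
Gr\"unbaum. A different stability property of that packing was recently applied to
acute sets by Gerencs\'er and Harangi \cite{GH}.

\begin{proof}
Suppose that $\E\tr P_X>n/R$. By (F5), $M_x\subseteq(n+1)B_2^n$, so
$R^{30}\le n(n+1)$. Thus both $R$ and $n$ are large when $R_0$ is large. We use
this below without further comment. Put $s_0=R^2/n$, and let $J$ be the least
integer with $(3/2)^J\ge2n^2$. Then
\[
s_0\le n^{-1/2},\qquad J\le6\ln n,\qquad e^{(J+1)s_0}\le3/2 .
\]

\medskip\noindent\emph{Step 1: the subspace.}
Let $\bar P=\E P_X$, and let $F_0$ be the span of its eigenvectors with
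eigenvalues at least $1/(2R)$. Since $0\le\bar P\le\mathrm{Id}$ and
$\tr\bar P>n/R$, we have $\dim F_0\ge n/(2R)$.

For every integer $j>R$, write $Z_K=Z_j'+Z_j''$ as in Lemma \ref{lem:split}, with
$t=j^{-75}$. The positive semidefinite matrix
$\Gamma=\sum_{j>R}j^{72}\,\E[Z_j''\otimes Z_j'']$ has trace at most
$Cn\sum_{j>R}j^{-3}\le n/(4R)$. So the span $F_1$ of its eigenvectors with
eigenvalues at most $1$ has codimension at most $n/(4R)$.

Let $P$ be the orthogonal projection on $F=F_0\cap F_1$. Then $\dim F\ge n/(4R)$,
and for every unit vector $u$,
\begin{align}
|Pu|&\le2R\,|\bar Pu|\le2R\,\E|P_Xu|,\label{eq:P}\\
\E|\ip{u}{PZ_j''}|&\le j^{-36}\qquad(j>R).\label{eq:small}
\end{align}

\medskip\noindent\emph{Step 2: the auxiliary bodies.}
Put
\[
\beta_j=\eps(3/2)^j,\qquad r_j=1-5\eps+\beta_j,\qquad
\delta_j=\tfrac1{20}\min\{\beta_j,1\}.
\]
For $0\le s\le s_0$, let $T=e^{sP}$ and $a_j=1-e^{-js}\le js$, and define
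\[
G_s=\{z:\|T^jz\|_K\le r_j\ \text{for }0\le j\le J\},\qquad
\Omega_s=2(1+5\eps)\,T^{-1}G_s .
\]
The condition with $j=0$ gives $G_s\subseteq(1-4\eps)K$. Since $r_j\ge3/4$,
$B_2^n\subseteq K$ and $\|T^j\|\le3/2$ for $j\le J+1$, we also have
$\frac12B_2^n\subseteq G_s$. Moreover,
\begin{equation}\label{eq:Omega}
\alpha\,\frac{\vol\Omega_s}{\vol G_s}\le e^5R\,e^{-s\dim F}.
\end{equation}

We claim that for $y\in K$ and $z\in G_s$,
\begin{equation}\label{eq:shift}
z+a_jPy\in(1+\delta_j)G_s\ \text{ for }1\le j\le J
\quad\Longrightarrow\quad y+z\in\Omega_s .
\end{equation}
We must check that $\|T^j(y+z)\|_K\le2(1+5\eps)r_{j-1}$ for $1\le j\le J+1$.
For $j\le J$, use the identity $T^j(y+z)=y+T^j(z+a_jPy)$ and the bound
$\delta_jr_j\le\beta_j/10$. They give
\[
\|T^j(y+z)\|_K\le1+(1+\delta_j)r_j\le2-5\eps+\tfrac{33}{20}\beta_{j-1}
\le2r_{j-1}+5\eps\le2(1+5\eps)r_{j-1}.
\]
For $j=J+1$, (F5) and $\beta_J\ge2n$ give
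$\|T^{J+1}(y+z)\|_K\le3(n+1)\le2r_J$. This proves \eqref{eq:shift}.

\medskip\noindent\emph{Step 3: comparing $\tilde X$ with $Z_K$.}
Let $Z_0$ be an independent uniform point of $(1-4\eps)K$, and put
$W=(\tilde X+Z_0)/2$. Then $W\in K$ and $\tilde X=2W-Z_0$. By Lemma
\ref{lem:overlap}(i), the density $f_W$ of $W$ satisfies
\[
\vol K\int f_W^2\le2^n\alpha(1-4\eps)^{-n}\le CR .
\]
The density of $Z_0$ clearly satisfies the same bound. By the Cauchy-Schwarz
inequality, for every Borel function $\psi\ge0$,
\begin{equation}\label{eq:dom}
\E\psi(W)+\E\psi(Z_0)\le C\sqrt R\,\bigl(\E\psi(Z_K)^2\bigr)^{1/2}.
\end{equation}
Taking $\psi=\ip{\xi}{\cdot}^2$ and using (F4), we obtain
\begin{equation}\label{eq:moment}
\E\ip{\xi}{\tilde X}^2\le C\sqrt R\,|\xi|^2\qquad(\xi\in\R^n).
\end{equation}

\medskip\noindent\emph{Step 4: absorbing the dilation.}
Define
\[
\phi(s)=\int|Pu|\,d\tau_{G_s}(u),\qquad
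p_s(x)=\PP(\tilde X+Z_{G_s}\in\Omega_s\mid X=x).
\]
Call $s\in[0,s_0]$ \emph{admissible} if $s=0$ or $\phi(s)\le R^{-10}$. We show that
for every admissible $s$,
\begin{equation}\label{eq:good}
\PP\bigl(p_s(X)<\tfrac12\bigr)\le R^{-13}.
\end{equation}
Write $G=G_s$, and consider the events
\[
E_0=\{Z_G+sR\,P\tilde X\notin G\},\qquad
E_j=\{Z_G+a_jP\tilde X\notin(1+\delta_j)G\}\quad(R<j\le J).
\]
For $j\le R$ we have $0\le a_j\le sR$. So if $E_0$ does not occur, then
$Z_G+a_jP\tilde X\in G$ for all these $j$, by convexity. By \eqref{eq:shift},
\begin{equation}\label{eq:union}
1-p_s(X)\le\PP(E_0\mid X)+\sum_{R<j\le J}\PP(E_j\mid X).
\end{equation}

For the first term, use Lemma \ref{lem:transl}(i), Minkowski's integral inequality
and \eqref{eq:moment}. Since $ns\le R^2$ and $s$ is admissible,
\begin{equation}\label{eq:E0}
\E\bigl[\PP(E_0\mid X)^2\bigr]\le\E\,\pi_G(sR\,P\tilde X)^2
\le C(nsR)^2\sqrt R\,\phi(s)^2\le CR^{-27/2}.
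\end{equation}

Now let $R<j\le J$, so that $a_j\le j^3/n$. Fix a real number $a$ with
$|a|\le4j^3/n$. The point $Z_G+aPZ_K$ is the midpoint of $Z_G+2aPZ_j'$ and
$Z_G+2aPZ_j''$. By Lemma \ref{lem:transl}(i) and \eqref{eq:small},
\[
\PP(Z_G+2aPZ_j''\notin G)\le\E\,\pi_G(2aPZ_j'')\le2n|a|\,j^{-36}\le8j^{-33}.
\]
The vector $2aPZ_j'$ satisfies the moment condition of Lemma \ref{lem:transl}(iii)
with $\kappa^2=64j^{81}/n^2$. Since $R<j\le6\ln n$,
\[
n\delta_j=\tfrac1{20}\min\{(3/2)^j,n\}\ge\tfrac1{20}e^{j/6}\ge1024\,j^{81}
=16n^2\kappa^2 .
\]
Hence $\PP(Z_G+2aPZ_j'\notin(1+\delta_j)G)\le e^{-n\delta_j}\le j^{-33}$. By
convexity,
\begin{equation}\label{eq:q}
\PP\bigl(Z_G+aPZ_K\notin(1+\delta_j)G\bigr)\le9j^{-33}\qquad(|a|\le4j^3/n).
\end{equation}
Next, $Z_G+a_jP\tilde X$ is the midpoint of $Z_G+4a_jPW$ and $Z_G-2a_jPZ_0$. Apply
\eqref{eq:dom} to the functions
\[
\psi(w)=\PP\bigl(Z_G+aPw\notin(1+\delta_j)G\bigr),\qquad a\in\{4a_j,-2a_j\}.
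\]
As $\psi^2\le\psi$, it follows from \eqref{eq:q} that
$\PP(E_j)\le C\sqrt R\,j^{-33/2}\le Cj^{-16}$. Thus the sum in \eqref{eq:union} has
expectation at most $CR^{-15}$.

By this bound, \eqref{eq:E0} and Markov's inequality, both terms on the right of
\eqref{eq:union} are at most $1/4$ outside an event of probability
$CR^{-27/2}\le R^{-13}$. This proves \eqref{eq:good}.

\medskip\noindent\emph{Step 5: a continuity argument.}
Let $s$ be admissible, and put $w(x)=n\int|\Sigma_x^{1/2}u|\,d\tau_{G_s}(u)$.
Lemma \ref{lem:overlap}(ii), Lemma \ref{lem:transl}(ii) and \eqref{eq:Omega} give
\[
\E\bigl[p_s(X)^2\sqrt{w(X)}\,\bigr]\le CR .
\]
By the definition of $P_x$,
\[
\int|P_xu|\,d\tau_{G_s}(u)\le\min\{2,R^{-30}w(x)\}\le\sqrt2\,R^{-15}\sqrt{w(x)} .
\]
We use the bound $2$ when $p_s(X)<\frac12$, and the last bound otherwise. Together
with \eqref{eq:P} and \eqref{eq:good}, this yields
\[
\phi(s)\le2R\,\bigl(2R^{-13}+CR^{-14}\bigr)\le\tfrac12R^{-10}.
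\]
So $\phi(0)\le\frac12R^{-10}$, and $\phi$ takes no value in the interval
$(\frac12R^{-10},R^{-10}]$.

The gauge of $G_s$ is $\max_{j\le J}\|e^{jsP}z\|_K/r_j$, so $G_s$ depends
continuously on $s$ in the Hausdorff metric. Volume is continuous and the surface
area measure is weakly continuous in this metric. Hence $\phi$ is continuous, and
it follows that $s_0$ is admissible.

Now \eqref{eq:good} gives $\E\,p_{s_0}(X)\ge1/4$. Since $s_0\dim F\ge R/4$,
inequalities \eqref{eq:mass} and \eqref{eq:Omega} imply
\[
\tfrac1{16}\le e^5R\,e^{-R/4}.
\]
This is false for large $R$, and the proposition is proved.
\end{proof}

\subsection{Completing the proofs}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:gain}]
By \eqref{eq:base} we may assume that $\ell\ge1$. The statement is invariant under
invertible linear maps, so we may also assume that $K$ is isotropic. Let
$\lambda_1(x),\dots,\lambda_n(x)$ be the eigenvalues of $\Sigma_x^{1/2}$. By (F3),
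$\vol M_x\le(2\pi e)^{n/2}\prod_i\lambda_i(x)$. With (F5) this gives
\[
\ln m(x)\le C+\frac1n\sum_{i=1}^n\ln\bigl(n\lambda_i(x)\bigr)
\le C+30\int_1^\infty\frac{\#\{i:n\lambda_i(x)\ge R^{30}\}}{n}\,\frac{dR}R .
\]
Put $\Lambda=\max\{R_0,2^n\alpha(X)\}$, and take expectations at $x=X$. The
fraction under the integral is always at most $1$. For $R\ge\Lambda$, its
expectation is at most $1/R$ by Proposition \ref{prop:key}. Therefore
\[
\ln\ell\le C+30\ln\Lambda .
\]
By \eqref{eq:base}, $\Lambda\le C2^n\alpha(X)$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
By Lemma \ref{lem:wet}, if $c_1>0$ is a sufficiently small universal constant, then
the set $U'=\{x\in U:m(x)>c_1\sqrt\ell\}$ has volume at least $\frac12\vol U$.
Apply Theorem \ref{thm:gain} to a uniform random point of $U'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translate $K$ so that it is centered, and put $K_0=K\cap-K$. A maximal packing by
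translates of $\frac14K_0$ centered in $K$ shows, by (F1), that
\[
N(K,\tfrac12K)\le\frac{\vol(\frac54K)}{\vol(\frac14K_0)}\le10^n .
\]
This settles the dimensions $n<10$, so let $n\ge10$.

We cover $(1-\eps)K$ by translates of $(1-2\eps)K$, chosen one at a time. At each
stage let $U$ be the part not yet covered, and write $\vol U=(\ell/n)^n\vol K$. As
long as $\ell\ge1/8$, add a translate given by Corollary \ref{cor:vol}. When
$2^i\le\ell<2^{i+1}$ for an integer $i\ge-3$, such a step multiplies $\vol U$ by at
most $1-c2^{i/60}2^{-n}$. After at most $1+Cn2^n2^{-i/60}$ of these steps the volume
has dropped by a factor $2^n$, and so $\ell<2^i$. Since $\ell\le n$ at the start,
the total number of translates used is at most
\[
\sum_{-3\le i\le\log_2n}\bigl(1+Cn2^n2^{-i/60}\bigr)\le Cn2^n .
\]

When the process stops, (F1) gives
$\vol U<(\eps/8)^n\vol K\le\vol(\frac\eps4K_0)$. Let $x\in(1-\frac54\eps)K$. The set
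$x+\frac\eps4K_0$ lies in $(1-\eps)K$ and has larger volume than $U$. It therefore
meets one of the chosen translates $u+(1-2\eps)K$. Since $K_0=-K_0\subseteq K$, it
follows that $x\in u+(1-\frac74\eps)K$.

Thus $Cn2^n$ translates of $(1-\frac74\eps)K$ cover $(1-\frac54\eps)K$. Finally,
$(1-\frac74\eps)/(1-\frac54\eps)\le1-\frac\eps2$, and the theorem follows by
rescaling.
\end{proof}

\end{document}
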